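\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\KL}{{\rm KL}}
\newcommand{\DTC}{{\rm DTC}}
\newtheorem{theo}{\sc Theorem}[section]
\newtheorem{prop}[theo]{\sc Proposition}
\newtheorem{lemm}[theo]{\sc Lemma}
\newtheorem{coro}[theo]{\sc Corollary}
\theoremstyle{remark}
\newtheorem{prob}[theo]{\sc Problem}
\numberwithin{equation}{section}

\begin{document}
\title{Smooth realization in positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an ergodic transformation of positive entropy is isomorphic to a volume preserving $C^\infty$ diffeomorphism of a fixed closed manifold, provided it has a finite generator for which the mutual information between two adjacent blocks of length $n$ grows more slowly than every power of $n$. This applies in particular to the non-Bernoulli $K$-automorphisms of Ornstein and of Ornstein and Shields. The proof combines approximation by conjugation over a Bernoulli base with concentration of measure and the relative isomorphism theory.
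\end{abstract}
\maketitle

\section{Smooth realization. Zero and positive entropy}

This paper gives a condition on the block entropies of a stationary process of positive entropy which guarantees that it has a \emph{smooth model}, that is, an isomorphic $C^\infty$ diffeomorphism of a compact manifold preserving a smooth volume. The statement and the plan of the construction are in the next section. We first recall the context.

Which transformations have smooth models is the smooth realization problem, see Fayad and Katok \cite[Section 7.2]{FK}. For a long time finiteness of entropy was the only known restriction. There are general realization theorems if one gives up differentiability \cite{LT} or compactness \cite{AOW}. However, the recent preprint \cite{OAI} constructs an ergodic transformation of zero entropy without a smooth model. The task is therefore to find intrinsic conditions under which a model exists.

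In zero entropy, models of transformations given in advance come from the approximation by conjugation method of Anosov and Katok \cite{AK}. Examples are nonstandard models of Liouvillean rotations \cite{FSW} and models of the circular systems of Foreman and Weiss \cite{FW}.

In positive entropy, Bernoulli shifts have smooth models because smooth Bernoulli flows exist \cite{OW}. Smooth $K$-automorphisms which are not Bernoulli were found by Katok \cite{K}, and further ones in \cite{R2,KRV,GK}. These examples are skew products designed to be smooth. To our knowledge there has been no realization theorem for a general class of positive entropy processes, and no smooth model of the first non-Bernoulli $K$-automorphisms \cite{O,OS}.

Our point of view is that the failure of the Bernoulli property is carried by a small amount of information which is stored for a long time. Storage is an elliptic phenomenon, and it can be arranged by successive conjugations. A hyperbolic base renews the stored information at all time scales.

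\section{Statement and description of the construction}

\subsection{Formulation of results}
Let $T$ be an ergodic automorphism of a Lebesgue probability space $(X,\mu)$, with a finite generator $P$ and entropy $h$. Write $P^n=\bigvee_{0\le t<n}T^{-t}P$ and
$$E(n)=H(P^n)-nh,\qquad I(n)=2H(P^n)-H(P^{2n}).$$
The function $E$ is nondecreasing, and $I(n)$ is the mutual information between two adjacent blocks of length $n$. We have $I\le 2E$ and $E(n)=\sum_{j\ge0}2^{-j-1}I(2^jn)$. Hence $E(n)\le n^{o(1)}$ if and only if $I(n)\le n^{o(1)}$.

\begin{theo}\label{main}
There is a closed connected manifold of dimension $17$, with a smooth volume, which has the following property. Every ergodic automorphism of positive entropy with a finite generator such that $I(n)\le n^{o(1)}$ is isomorphic to a volume preserving $C^\infty$ diffeomorphism of this manifold.
\end{theo}

No mixing property is assumed, and the Pinsker factor of $T$ may be nontrivial.

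\begin{coro}
The following transformations have smooth models.
\begin{enumerate}
\item The $K$-automorphisms of Ornstein \cite{O} and of Ornstein and Shields \cite{OS}.
\item The skew products $[T_0,T_0^{-1}]$ and $[T_0,\Id]$ over the two-shift, for every ergodic $T_0$ with a finite generator $Q$ such that $H(Q^n)\le n^{o(1)}$, for instance every ergodic interval exchange.
\end{enumerate}
\end{coro}

\begin{proof}
In (2) the natural generator satisfies $E(n)\le H(Q^{2n+1})$.

In (1), an $r$-block consists of independent $(r-1)$-blocks and of constant runs, whose lengths are determined by one random integer. Its length $h_r$ satisfies $2h_{r-1}\le h_r\le h_{r-1}^{O(1)}$. Take the least $r$ with $h_r\ge 2n$. The window $[-n,n)$ meets at most two $r$-blocks and, on average, boundedly many runs outside the $r$-blocks. Reveal these runs and the positions of these blocks, together with the random integers of the blocks of order at most $r$ containing the origin. These data have entropy $O(\log^2n)$, and given them the two halves of the window are independent. So $I(n)=O(\log^2n)$.
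\end{proof}

\subsection{General scheme}
The model $f$ is a skew product with fiber $\TT^3$ over a Bernoulli diffeomorphism $S=S_C\times S_D$ of a manifold $\Omega=C\times D$. It is the limit, along a subsequence, of
$$G_k\circ(S\times\Id)\circ G_k^{-1},\qquad G_k=g_1\circ\dots\circ g_k,$$
where $g_k(\omega,u)=(\omega,g_k(\omega)u)$ preserves the volume in each fiber.

The factor $C$ is a \emph{clock}, which cuts time into blocks of length $n_k$ for every $k$. The factor $D$ is a \emph{source} of random binary digits. During a block of length $n_k$ the leading digits of $u_k=G_k(\omega)^{-1}u$ hold a \emph{label}. This is a short description of a $P$-name, chosen so that the names in different blocks are almost independent given their labels. The map $g_k$ computes the labels of the shorter blocks from this label and from random digits.

The ratio $n_{k+1}/n_k$ cannot be taken large, so the usual argument for convergence is not available. Instead, $C$ and $D$ contain fairly thick regions where the motion is very slow. Whenever the data used by $g_k$ are about to change, the orbit enters such a region. There $g_1,\dots,g_k$ are undone one after another, and then rebuilt with the new data.

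\subsection{Choice of the scales}
Let $\alpha$ be the number with partial quotients $4^i$, and let $q_i=2^{i^2+O(i)}$ be the denominators of its convergents. By the hypothesis there is a function $\Delta$, the integer part of an increasing concave function, such that for large $i$
$$i^{9/10}\le\Delta(i)=o(i),\qquad E(2^{2i^2})\le 2^{i\Delta(i)/100}.$$
Take $i_1$ large and put
$$i_{k+1}=i_k+\Delta(i_k),\qquad R_k=q_{i_{k+1}}/q_{i_k},\qquad M_k=\lfloor R_k^{1/3}\rfloor .$$
Let $n_k$ be the largest multiple of $M_k$ below $(1-2^{-k})\bar\tau q_{i_k}$, where $\bar\tau$ is the absolute constant of \S\ref{clock}. Then $n_{k+1}\sim R_kn_k$ and
\begin{equation}\label{scales}
\begin{gathered}
R_k=n_k^{o(1)},\qquad R_{k+1}=R_k^{1+o(1)},\\
\log R_k\ge(\log n_k)^{9/10}\ge k^{10},\qquad E(n_k)\le R_k^{1/100}.
\end{gathered}
\end{equation}
A sparse sequence $k_0<k_1<\cdots$ will be chosen in \S\ref{choice}. We put $g_k=\Id$ for $k\le k_0$, and call the levels $k_j$, $j\ge1$, \emph{special}.

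\subsection{Results from the isomorphism theory}
All Bernoulli shifts in this list have finite entropy.
\begin{itemize}
\item[(T1)] (Thouvenot \cite{T1}.) Let $\Z$ be ergodic of finite entropy, $B$ a Bernoulli shift, and $P^*$ a finite partition of $\Z\times B$. The factor generated by $\Z$ and $P^*$ is isomorphic over $\Z$ to the product of $\Z$ with a Bernoulli shift. It is also relatively finitely determined, in the following sense. Let $\varepsilon>0$, and let $P'$ be a partition of an ergodic extension of $\Z$. If the law of $(P',\Z)$ is weakly close enough to that of $(P^*,\Z)$, and $h(P^*|\Z)-h(P'|\Z)$ is below a small enough positive bound, then the two processes have a joining over $\Z$ with $\PP(P'\ne P^*)<\varepsilon$.
\item[(T2)] If $T_1,T_2$ are ergodic of finite entropy and $T_1\times B\cong T_2\times B$ for a Bernoulli shift $B$, then $T_1\cong T_2$. Thouvenot \cite{T2} proved this under the weak Pinsker property, which always holds by Austin \cite{A}.
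\item[(T3)] (Rudolph \cite{R1}.) A weakly mixing compact group extension of a Bernoulli shift is Bernoulli.
\item[(T4)] (Pesin \cite{P,BP}.) A weakly mixing volume preserving smooth flow on a closed manifold, whose Lyapunov exponents transverse to the flow are nonzero, is Bernoulli.
\end{itemize}

\section{A criterion for isomorphism}

\subsection{Statement}
We identify a factor with its $\sigma$-algebra, and a partition with a random variable observed at time $0$. A \emph{noise over} a factor $\Z$ is a stationary process $U=(U_t)_{t\in\ZZ}$ of independent uniform variables, defined on some extension of the system and independent of $\Z$. To \emph{attach} an extension along a factor is to form the relatively independent joining over that factor.

\begin{prop}\label{criterion}
Let $X$ and $Y$ be systems with a common factor $C$, whose points are denoted by $c$. Assume that $X$ is ergodic and $h(C)<h(X)=h(Y)<\infty$. Let $Z_k$ and $Z_k'$ be finite partitions of $X$ and $Y$ with the same index sets. Let $\X_k$ be the factor generated by $C$ and the $Z_j$, $j\ge k$, and define $\Y_k$ in the same way. Suppose that:
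\begin{enumerate}
\item $\sum_k h(Z_k|C)$ and $\sum_k h(Z_k'|C)$ converge.
\item The probability that $Z_k$ changes in one step tends to $0$, and likewise for $Z_k'$. The mean variation distance between their conditional laws given $c$ tends to $0$.
\item There are measurable maps $\varphi_k$, summable numbers $\varepsilon_k$, and noises $U$ over $\X_{k+1}$ and $U'$ over $\Y_{k+1}$, such that
$$\PP\big(Z_k\ne\varphi_k(Z_{k+1},c,U)\big)\le\varepsilon_k,\qquad
\PP\big(Z'_k\ne\varphi_k(Z'_{k+1},c,U')\big)\le\varepsilon_k.$$
\item For every finite partition $Q$ of $X$, every $\varepsilon>0$ and all large $k$, there are a noise $U$ over $\X_k$ and a map $\varphi$ with $\PP(Q\ne\varphi(Z_k,c,U))<\varepsilon$. The same holds for $Y$.
\end{enumerate}
Then $X$ and $Y$ are isomorphic.
\end{prop}

The proof is a category argument in a space of joinings, in the manner of Burton and Rothstein (see \cite{BKS}).

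\subsection{Two lemmas}
Both are versions of standard steps in Ornstein's theory.

\begin{lemm}\label{coupling}
Let $\Z$ be a factor. Suppose that a stationary $\Z$-measurable sequence of times carries finite valued variables $\zeta_i$ and $\Z$-measurable laws $\pi_i$. Let $\nu_i$ be the law of $\zeta_i$ given $\Z$ and the earlier $\zeta_j$. Any measurable stationary choice of couplings of $\nu_i$ with $\pi_i$ is realized by pairs $(\zeta_i,\tilde\zeta_i)$, where $\tilde\zeta_i$ is drawn from $\pi_i$ by means of the value at the $i$-th time of a noise over $\Z$.
\end{lemm}

\begin{proof}
Given the point of the system, draw the $\tilde\zeta_i$ independently from the couplings conditioned on $\zeta_i$. The earlier $\tilde\zeta_j$ carry no information on $\zeta_i$ beyond $\Z$ and the earlier $\zeta_j$. Hence, given $\Z$, the $\tilde\zeta_i$ are independent with laws $\pi_i$. Cut $[0,1]$ into intervals according to $\pi_i$, and draw the noise uniformly from the interval of $\tilde\zeta_i$. At the other times draw it independently.
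\end{proof}

\begin{lemm}\label{copy}
Let $Y$ be ergodic and nonatomic of finite entropy, with a factor $\Z$. Let $P^*$ be a finite valued process joined with $Y$, such that $(P^*,\Z)$ is ergodic and $h(P^*|\Z)\le h(Y|\Z)$. For every $\delta>0$ there are partitions $P'$ of $Y$ with $h(P'|\Z)>h(P^*|\Z)-\delta$ and with the law of $(P',Y)$ arbitrarily weakly close to that of $(P^*,Y)$.
\end{lemm}

\begin{proof}
Let $Q$ be a finite generator of $Y$ refining a generator of $\Z$. Take a Rokhlin tower of height $N$ and measure $1-o(1)$ whose base is independent of $Q^N$. For each $Q$-name $q$ draw a word $\pi(q)$, independently, from the law of the $P^*$-name given $q$. Write it on the column of $q$. This defines $P'$.

Since $\max_q\PP(q)\to0$, every finite dimensional distribution of $(P',Q)$ converges in probability to that of $(P^*,Q)$ as $N\to\infty$.

Let $r$ be the $\Z$-name determined by $q$. Given $q$ and $\pi(q)=p$, the measure of $\pi^{-1}(p)$ conditioned on $r$ has expectation at most $\PP(q|r)+\PP(p|r)$. By Jensen's inequality and the Shannon--McMillan theorem, $H(\pi(q)|r)$ has expectation at least $Nh(P^*|\Z)-o(N)$. Moreover
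$$h(Y|P'\vee\Z)\le \frac{H(q|r)-H(\pi(q)|r)}N+o(1),\qquad \frac{H(q|r)}N\to h(Y|\Z).$$
So the bounded variable $h(P'|\Z)$ has expectation at least $h(P^*|\Z)-o(1)$, and some outcome has both properties.
\end{proof}

\subsection{Proof of Proposition \ref{criterion}}
Call a coupling of $X$ and $Y$ over $C$ \emph{$k$-split} if $X$ is independent of $\Y_k$ given $\X_k$, and $Y$ is independent of $\X_k$ given $\Y_k$. As the marginals are fixed, this is a closed linear condition. Let $\mathcal J$ be the set of joinings over $C$ which are $k$-split for all large $k$ and satisfy $\PP(Z_k\ne Z_k')\to0$.

\subsubsection{The set $\mathcal J$ is not empty}
By (2), there are couplings of $\X_K$ and $\Y_K$ over $C$, not necessarily invariant, for which $Z_K$ and $Z_K'$ agree at any fixed time with probability tending to $1$ as $K\to\infty$.

Given a coupling of $\X_{k+1}$ and $\Y_{k+1}$, add a noise $U$ independent of both. Attach $\X_k$ along $(\X_{k+1},U)$ and $\Y_k$ along $(\Y_{k+1},U)$, using the joinings in (3). The probability of disagreement at any time grows by at most $2\varepsilon_k$. Descend in this way from $K$ to the lowest level, and finally attach $X$ and $Y$. The result is $k$-split for all $k\le K$. A weak limit as $K\to\infty$, followed by a limit of time averages, belongs to $\mathcal J$.

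\subsubsection{Ergodicity of $Y$}
By (4), the indicator of an invariant set is $\varepsilon$-close in measure to some $\varphi(Z_k',c,U)$. Attach $U$ to a joining from $\mathcal J$. For large $k$ it is then independent of $\X_k\vee\Y_k$, and the indicator is $2\varepsilon$-close to $\varphi(Z_k,c,U)$. The latter function lives on the ergodic system $\X_k\times U$. By the ergodic theorem the indicator is $2\varepsilon$-close in $L^1$ to a constant. So $Y$ is ergodic.

\subsubsection{Density}
Let $P,Q$ be finite generators of $X,Y$. The joinings for which $P$ is at distance less than a given number from a $Y$-measurable partition form an open set. We show that it is dense in the closure of $\mathcal J$. By symmetry and Baire's theorem, the closure then contains the graph of an isomorphism.

Fix $\lambda\in\mathcal J$ and $\delta>0$. Take $\varepsilon$ much smaller than $\delta$, then $k$ large, and $U,\varphi$ as in (4) for $P$. We may assume that $\varphi$ uses $U$ only through a finite partition of $[0,1]$. Attach $U$ to $\lambda$, so that it is independent of $\X_k\vee\Y_k$. The partition $P^*=\varphi(Z_k',c,U)$ is $2\varepsilon$-close to $P$. By (1), the excess of $h(P^*|\Y_k)$ over $h(Y|\Y_k)$ is small with $\varepsilon$, while $h(Y|\Y_k)$ is close to $h(Y|C)>0$.

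With additional finite valued noise, cut time into very long random intervals, and replace $P^*$ by a constant symbol on each of them with probability $\delta$. This multiplies $h(P^*|\Y_k)$ by at most $1-\delta$, up to an arbitrarily small error. We absorb the change into $\varphi$ and $U$. Now $h(P^*|\Y_k)\le h(Y|\Y_k)$, and the errors are $O(\delta)$.

Lemma \ref{copy} gives a partition $P'$ of $Y$ such that $(P',Q)$ is weakly close to $(P^*,Q)$. By (T1), $Y$ can be joined with a noise $U$ over $\Y_k$ so that $\PP(P'\ne\varphi(Z_k',c,U))<\delta$.

Define $\lambda'$ as follows. Restrict $\lambda$ to $\X_k\vee\Y_k$ and add an independent noise $U$. Attach $X$ along $(\X_k,U)$ as before, and attach $Y$ along $(\Y_k,U)$ by the new joining. Then $\lambda'$ is $k$-split and agrees with $\lambda$ on $\X_k\vee\Y_k$, so $\lambda'\in\mathcal J$. Also $\lambda'(P\ne P')=O(\delta)$. On any fixed window the law of $(P,Q)$ under $\lambda'$ is therefore close to that of $(P',Q)$, hence to that of $(P^*,Q)$, hence to that of $(P,Q)$ under $\lambda$. \qed

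\section{Labels for long words}

Let $\bar d$ be the transportation distance for the normalized Hamming metric on words $a=(a_1,\dots,a_M)$ in a finite alphabet, and $\KL$ the relative entropy. The dual total correlation of a law $\mu$ is
$$\DTC(\mu)=H(a)-\sum_i H(a_i\,|\,a_j,\ j\ne i)\ \ge0 .$$
The idea of using it to decompose $\mu$ into concentrated pieces is due to Austin \cite{A}. We need a cruder decomposition than his, but with explicit constants.

\begin{lemm}\label{labels}
Let $0<\varepsilon<1$ and $J=\lceil(4\DTC(\mu)+4)/\varepsilon\rceil$. The words can be divided into at most $e^{3J}$ sets, one of which has measure at most $\varepsilon$, so that for each other set $L$ and every law $\nu$
$$\bar d(\nu,\mu_L)\le 2\sqrt{\big(\KL(\nu|\mu_L)+\log 3J^2\big)/M}.$$
Here $\mu_L$ is $\mu$ conditioned on $L$.
\end{lemm}

\begin{proof}
Put $\Psi=\DTC-\frac12H$. Among the finite convex decompositions $\mu=\sum w_z\pi_z$ choose one minimizing $\sum w_z\Psi(\pi_z)$. It exists by Carath\'eodory's theorem and compactness. Comparison with the trivial decomposition shows that the mutual information between $z$ and $a$ is at most $2\DTC(\mu)$.

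Let $\pi=\pi_z$ and $\nu\ll\pi$. Split from $\pi$ a small multiple of $\nu$. By minimality $\Psi(\nu)\ge\Psi(\pi)+\Psi'(\pi)(\nu-\pi)$, which reads
$$\KL(\nu|\pi)\le 2\sum_i\int\KL\big(\nu(a_i|a_j,j\ne i)\,\big|\,\pi(a_i|a_j,j\ne i)\big)\,d\nu .$$
We now follow Herbst's argument. Suppose that $\phi$ has mean zero for $\pi$ and changes by at most $1$ when one letter changes. Let $\psi(t)=\log\int e^{t\phi}d\pi$, and take $\nu$ proportional to $e^{t\phi}\pi$. Each term of the sum is at most $t^2/8$. Thus $t\psi'-\psi\le Mt^2/4$, and $\psi\le Mt^2/4$. For any $\nu$ we get $t\int\phi\,d\nu\le\KL(\nu|\pi)+Mt^2/4$. By Kantorovich duality,
\begin{equation}\label{transport}
\bar d(\nu,\pi_z)\le\sqrt{\KL(\nu|\pi_z)/M}.
\end{equation}

The variable $\log(\pi_z(a)/\mu(a))$ has mean absolute value at most $2\DTC(\mu)+2$. So it lies in $(-J,J)$ with probability at least $1-\varepsilon/2$. As long as the words not yet used have measure greater than $\varepsilon$, we can find $z$ and a set $L$ of unused words with $\pi_z(L)\ge\varepsilon/4J$, on which this variable stays in a unit subinterval of $(-J,J)$. Then $\mu(L)\ge e^{-J}/J^2$ and $\mu_L\le3J^2\pi_z$. The first inequality bounds the number of sets. The second, with \eqref{transport} applied to $\nu$ and to $\mu_L$, gives the estimate.
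\end{proof}

We regard a $P$-name of length $n_k$ as a word of $M_k$ \emph{letters} of equal length. Then
$$\DTC\le\sum_iI(a_i\,;\,a_j,j\ne i)\le M_k\Big(\sum_iH(a_i)-H(a)\Big)\le M_k^2E(n_k).$$
Apply the lemma with $\varepsilon=2^{-k}$. The resulting sets of positive measure are the \emph{labels} of level $k$. By \eqref{scales} they form a set $\LL_k$ with $\log|\LL_k|\le R_k^{0.7}$ for large $k$.

\section{Construction of the base}

\subsection{A flow with a slit}\label{clock}
We slow down a linear flow on the torus, as in Kochergin's examples \cite{Ko}, but in such a way that the spectrum remains discrete.

Let $I_i$ be the short arc between $0$ and $q_{i-1}\alpha$, so that $|I_i|\sim1/q_i$. Consider the special flow over the rotation by $\alpha$ under the function $\tau'=1+\sum_{i\ge3}d_i1_{I_i}$. The orbits which start in $I_i\setminus I_{i+2}$ and make $q_i$ returns form a tower of constant height $\mathsf h_i$. These towers exhaust the space. The tower of index $i$ consists of an initial part followed by complete crossings of the tower of index $i-1$.

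Choose inductively $d_i\in[2^{-i}q_i,2^{-i}q_i+\mathsf h_{i-1})$ so that $\mathsf h_i$ is a multiple of $\mathsf h_{i-1}$. From $\mathsf h_i|I_i|\le1+\sum_{j\le i}d_j|I_j|$ we get $\mathsf h_i=O(q_i)$ and $d_i\asymp2^{-i}q_i$. The heights of a point in the successive towers are compatible modulo the $\mathsf h_i$, and they determine the point. So this flow is isomorphic to the translation flow on the solenoid $\varprojlim\mathbb R/\mathsf h_i\ZZ$.

Let $\tau_i$ be the convolution of $d_i1_{I_i}$ with a fixed even smooth probability density, positive exactly on $(-1,1)$ and rescaled to $(-|I_i|,|I_i|)$. Put $\tau=1+\sum\tau_i$ and $\bar\tau=\int\tau$. The endpoints of $I_i$ differ by $q_{i-1}\alpha$. Therefore $\tau_i-d_i1_{I_i}$ is the coboundary of a function supported on a set of measure $O(q_{i-1}|I_i|)=O(4^{-i})$. By the Borel--Cantelli lemma, $\tau$ and $\tau'$ are cohomologous.

\begin{lemm}\label{slit}
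The special flow under $\tau$ is isomorphic to a smooth area preserving flow $\Phi^t$ of $\TT^2$.
\end{lemm}

\begin{proof}
Let $w_i=\frac14-\frac1{i+4}$. Take $\chi_i\ge0$ with integral $1$, symmetric about $\frac12$, supported in $[w_i,1-w_i]$, equal to its maximum on $[w_{i+1},1-w_{i+1}]$, and with $r$-th derivative $O(i^{2r})$. On the torus obtained from $[0,1]\times\TT$ by $(1,x)\sim(0,x+\alpha)$ consider
$$\dot x=0,\qquad \dot w=\Big(1+\sum\chi_i(w)\tau_i(x)\Big)^{-1}.$$
The return time is $\tau$. Replace $x$ by the coordinate
$$s=\frac1{L(w)}\int_0^x\Big(1+\sum\chi_i(w)\tau_i\Big),$$
where $L(w)$ is the integral over the whole circle. The flow is the locally Hamiltonian flow of $x$ for the smooth form $L(w)\,dw\wedge ds$. It remains to see that $x(w,s)$ is smooth near the slit $[\frac14,\frac34]\times\{0\}$.

At a point near the slit, let $i$ be the largest index with $(w,x)\in\operatorname{supp}\chi_i\times\operatorname{supp}\tau_i$. There $\chi_{i-1}\tau_{i-1}\gtrsim d_{i-1}$. As a function of $w$ and $\tilde x=x/|I_i|$, the coordinate $s$ has derivatives of each order bounded independently of $i$, and $\partial s/\partial\tilde x\ge2^{-O(i)}$. By the implicit function theorem,
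\begin{equation}\label{flat}
|\partial^rx|\le|I_i|\,2^{O_r(i)}\qquad(r\ge1).
\end{equation}
These bounds tend to $0$ at the slit, so $x$ is smooth.
\end{proof}

Let $I_k'$ be the arc $I_{i_k}$ with a proportion $2^{-k}$ removed at each end. Let $\T_k$ be the tower formed by the points $\Phi^t(\frac12,x)$, $x\in I_k'$, from $t=0$ until the $q_{i_k}$-th return to $w=\frac12$. Both ends of $\T_k$ lie in $\{\frac12\}\times I_{i_k}$.

The Denjoy--Koksma inequality, applied to $1+\sum_{i<i_k}\tau_i$, shows that the tower is higher than $n_k+1$. Its part $t<n_k$ has normalized area $1-O(2^{-k})$. Its orbits stay at distance at least $n_k^{-2}$ from $x=0$. Hence the chart $(x,t)$ and its inverse have derivatives of each order bounded by a power of $n_k$.

\subsection{The clock}\label{C}
We now remove the eigenfunctions by a very slow random change of time. Let $\gamma^t$ be the geodesic flow of a closed hyperbolic surface $\Sigma$. Let $\phi:T^1\Sigma\to\TT$ be the lift of a smooth map $\Sigma\to\TT$ which is onto on fundamental groups. Fix $t_0>0$, and let $\psi(a)$ be the real increment of $\phi$ along the orbit of $a$ in time $t_0$. On $T^1\Sigma\times\TT$ put
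$$W_\beta(a,\varrho)=(\gamma^{t_0}a,\ \varrho+\beta\psi(a)).$$
For a reduced fraction $\beta_j=p_j/p_j'$ the function $e_j=p_j'\varrho-p_j\phi(a)$ is invariant. On its level sets $W_{\beta_j}$ is the time $t_0$ map of the geodesic flow of a connected cover of $\Sigma$, and so it is mixing.

Let $s_j=A_j\cos2\pi e_j$. On $C=T^1\Sigma\times\TT\times\TT^2$ define
$$K_j(a,\varrho,z)=(a,\varrho,\Phi^{s_1+\dots+s_j}z),\qquad
S_j=K_{j-1}(W_{\beta_j}\times\Phi^1)K_{j-1}^{-1}.$$
Since $s_j$ is invariant, $K_{j-1}$ may be replaced by $K_j$ in the formula for $S_j$. Therefore $S_{j+1}\to S_j$ as $\beta_{j+1}\to\beta_j$.

\begin{lemm}\label{clockB}
If at each stage $A_j$ is large enough, and then $\beta_{j+1}\ne\beta_j$ is close enough to $\beta_j$, the $S_j$ converge in $C^\infty$ to a Bernoulli diffeomorphism $S_C$ of entropy $t_0$.
\end{lemm}

\begin{proof}
Fix a dense sequence of smooth functions of mean zero, and let $F$ be one of the first $j$. Expand $F\circ K_{j-1}$ in eigenfunctions of $\Phi$. By the Riemann--Lebesgue lemma, the average of $F\circ K_j$ over $(a,\varrho)$ tends to $0$ in $L^2$ as $A_j\to\infty$. When $p'_{j+1}$ is large, the conditional expectation of $F\circ K_j$ given $(e_{j+1},z)$ is close to this average.

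By mixing on the level sets, there is then a time at which the autocorrelations of these $j$ functions under $S_{j+1}$ are smaller than $1/j$. This persists if the later changes are small. So $S_C$ is weakly mixing. It is obtained from $\gamma^{t_0}$, which is Bernoulli \cite{OW}, by a circle extension followed by a solenoid extension. Apply (T3) twice.
\end{proof}

For $k_{j-1}<k\le k_j$ put $z_k=\Phi^{-(s_1+\dots+s_{j-1})}z$, and put $z_{k_0}=z$. Under $S_j$ the points $z_k$ with $k_{j-1}<k\le k_j+1$ move exactly by $\Phi^1$. We take the $\beta_j$ converging so fast that under $S_C$ every $z_k$ moves along $\Phi$ by a time between $\frac12$ and $2$.

A \emph{$k$-block} of an orbit of $S_C$ is a string of $n_k$ consecutive times during which $z_k$ climbs $\T_k$ with $\lfloor t\rfloor=0,1,\dots,n_k-1$. Different $k$-blocks are disjoint. For fast converging $\beta_j$ they cover a proportion $1-O(2^{-k})$ of the time.

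Cut $I_{i_k}$ into $\lceil2R_k\rceil$ equal arcs. The \emph{index} of a $k$-block is the arc containing its coordinate $x$. These arcs are shorter than $I_{i_{k+1}}$. Hence two blocks with the same index begin at least $q_{i_{k+1}}/2$ steps apart.

\subsection{The source}\label{D}
The random digits of all levels are stored in one circle coordinate $\sigma$. A rounding error in renewing the digits of one level would erase those of all deeper levels. So the increments of $\sigma$ must be exact dyadic numbers, and hence discontinuous. We make the flow smooth by stopping it at the discontinuities. Put
$$N_k=\lceil R_k^7\rceil,\qquad \bar N_k=N_1+\dots+N_k,\qquad \delta_k=n_k^{-1}R_k^{-1/2},$$
$$l_k=\lceil\log^2n_k\rceil,\qquad m_k=(N_k+3)l_k,\qquad m_0=0 .$$
The \emph{seed} of level $k$ consists of the binary digits of $\sigma$ in positions $\bar N_{k-1}+1,\dots,\bar N_k$.

Let $\Gamma$ be the hyperbolic automorphism of $\TT^2$ which performs $y_1\mapsto y_1+y_2$ and then $y_2\mapsto y_2+y_1$. The manifold $D$ has coordinates $w\in[0,1]$, $v,v',y\in\TT^2$ and $\sigma\in\TT$, with $(1,v,v',y,\sigma)\sim(0,\Gamma v,\Gamma v',y,\sigma)$.

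Let $V$ be the increasing homeomorphism of $[0,1]$ whose derivative on each interval $[2^{-k-1},2^{-k}]$, $k\ge0$, is a rescaled multiple of $e^{-1/(t(1-t))}$, and which maps this interval to one of length $\delta_k$ when $k\ge1$. Define $V_0$ in the same way from the intervals $[0,\frac12]$ and $[\frac12,1]$, each mapped onto itself. Both maps are smooth. The zeros of their derivatives are called \emph{walls}, and so are their images.

\subsubsection{The discontinuous flow}
Let $\dot w=1$. A \emph{passage} is a piece of orbit from $w=0$ to $w=1$. It has \emph{level} $k$ if it starts with $v_1\in V([2^{-k-1},2^{-k}])$. At level $0$ only $w$ moves.

At level $k\ge1$ cut $[\frac13,\frac23]$ into $2m_k$ equal \emph{steps}. In these steps, alternately, $y_1$ advances by the fractional part $\{y_2\}$ and $y_2$ advances by $\{y_1\}$. The rate is given by a bump function of $w$ supported in the middle third of the step. The coordinate at rest is the \emph{control} of the step. For $1\le i\le N_k$, in the step which starts from $\Gamma^{(i+1)l_k}y$, the coordinate $\sigma$ advances in the same way by $2^{i-1-\bar N_k}$ if the control lies in $[\frac12,1)$. The return map to $w=0$ is therefore
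$$F(v,v',y)=(\Gamma v,\Gamma v',\Gamma^{m_k}y),\qquad \sigma\mapsto\sigma+2^{-\bar N_k}\xi,$$
where $0\le\xi<2^{N_k}$ is the integer formed by the $N_k$ bits which were read.

\subsubsection{The smooth flow}
Let $0\le\chi\le1$ equal $1$ on $[\frac14,\frac34]$ and be supported in $(\frac18,\frac78)$. Let $\Theta:D\to D$ replace $v_1$ by $(1-\chi(w))v_1+\chi(w)V(v_1)$. In each step let it also replace the control $y_i$ by $(1-\tilde\chi)y_i+\tilde\chi V_0(y_i)$, where $\tilde\chi$ is $\chi$ rescaled to the step. Pull back the discontinuous vector field by $\Theta$, and multiply it by the Jacobian $J$ of $\Theta$.

The factor $J$ cancels the denominators produced by the pullback. The components which are discontinuous in a control $y_i$ contain the flat factor $V_0'(y_i)$. For $w\in[\frac13,\frac23]$ all components contain the flat factor $V'(v_1)$, and at level $k$ their derivatives of each order are at most $\delta_kn_k^{o(1)}$. So the new field is smooth. It has zero divergence off the walls, hence everywhere. Almost everywhere its flow is a time change of the previous one, with the same return map.

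By a smooth time change in $0<w<\frac18$, add $2+\cos2\pi v_1'$ to the return time. The flow still preserves a smooth volume. Finally multiply the field by a small constant, so that the return time $r$ is at least $1$ and the time one map $S_D$ has entropy less than $h$. In \S\ref{C} we take $t_0=h-h(S_D)$, so that $h(S)=h$.

\begin{lemm}\label{freq}
A time interval of length $t$ meets a passage of level at least $k$ with probability $O(2^{-k}+t\delta_k)$. An interval of length $q_{i_{k+1}}/4$ contains the beginning of a passage of level $k$ with probability $1-O(k^{-10})$.
\end{lemm}

\begin{proof}
The passages of level at least $k$ fill a volume $O(2^{-k})$ and have frequency $O(\delta_k)$. This gives the first claim.

The form of $V$ and $V_0$, and the bound $\log(1/\delta_j)=O(2^j)$, give $\operatorname{vol}\{J<\eta\}=O(1/|\log\eta|)$. Take $\eta=R_k^{-1/6}$. Outside probability $O(k^{-10})$ we have $J\ge\eta$ during half of the interval, which then contains at least $N\asymp\eta n_kR_k$ passages.

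The first coordinates of the points $\Gamma^jv$ are pairwise independent. By Chebyshev's inequality, the $v$ for which $N$ consecutive passages miss level $k$ have measure at most $1/(N\delta_k)=O(R_k^{-1/3})$. The passages starting from such $v$ fill a volume at most $\operatorname{vol}\{J<\eta\}+O(R_k^{-1/3}/\eta)$.
\end{proof}

\begin{lemm}\label{sourceB}
The diffeomorphism $S_D$ is Bernoulli.
\end{lemm}

\begin{proof}
The map $F$ is ergodic, as one sees from Fourier series in $y$. Since $0<\sum\delta_km_k<\infty$, its exponents are nonzero. By (T4) for the flow without the coordinate $\sigma$, and then (T3), it suffices to show that the whole flow is weakly mixing.

Restrict an eigenfunction to $w=0$ and take a nonzero Fourier coefficient in $\sigma$. We obtain a function $g$ of constant modulus with $g\circ F=e^{2\pi i\theta}g$, where $\theta=br-m\hat\xi$. Here $b$ is real, $m$ is an integer and $\hat\xi$ is the increment of $\sigma$.

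Let $p'$ be obtained from $p$ by adding a homoclinic point of $\Gamma$ to $v'$ or to $y$. Then $g(F^np')/g(F^np)\to1$ in measure as $|n|\to\infty$. Therefore
$$\sum_{n\in\ZZ}\big(\theta(F^np')-\theta(F^np)\big)\in\ZZ\quad\text{a.e.},$$
provided the series converges. For a change of $v'$ the sum is $b$ times a nonconstant continuous function of $v'$. So $b=0$.

Now add $\Gamma^{-2l_k}y^0$ to $y$, with $y^0$ a fixed nonzero homoclinic point, and let $p$ have level $k$. The first bit of this passage changes with a positive probability independent of $k$. Some other bit along the orbit changes with probability exponentially small in $l_k$. Hence $2^{-\bar N_k}m\in\ZZ$ for all large $k$, and $m=0$. So the eigenfunction is constant.
\end{proof}

Mark the first integer time of each passage, and let $\theta\in[0,1)$ be its delay after the start of the passage. Let $\V_k$ be the factor of $S_D$ generated by these marks, each carrying the following data about the start of its passage: the level, the dyadic cube of side $2^{-k}$ containing $(v,v',y,\theta)$, and the first $\bar N_{k-1}$ digits of $\sigma$. The $\V_k$ increase to the whole $\sigma$-algebra. Let $\V_k^+$ be obtained by adding $2^{\bar N_k}\sigma \bmod 1$ to these data.

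\begin{lemm}\label{seeds}
The seed of level $k$ produced by a passage of level $k$ has entropy at least $N_k\log2-O(\log n_k)$, given $\V_k^+$ and the seeds produced by the earlier passages of that level.
\end{lemm}

\begin{proof}
We compute entropies in the system induced on the marks, where level $k$ has frequency $\delta_k$. Carries from deeper digits can be read from $\V_k^+$. So the seeds and $\V_k^+$ determine the increments $\xi$ of level $k$, and it suffices to bound $h(\xi|\V_k^+)$ from below. Call a quantity \emph{negligible} if it is exponentially small in $l_k$, hence smaller than every power of $1/n_k$.

Code the sequence $(\Gamma^jy)_{j\in\ZZ}$ by a Markov partition. This gives a mixing finite Markov chain, independent of $(v,v')$. In each passage of level $k$ hide the symbols in positions $l_k,\dots,m_k-l_k$. Let $\G$ be generated by $v$, $v'$ and the other symbols. Then
\begin{equation}\label{split}
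h(\xi|\V_k^+)\ge h(\xi|\G)-h(\V_k^+|\G).
\end{equation}

Given $\G$, the hidden words are independent. Up to a negligible probability, the bits of $\xi$ are functions of windows of radius $l_k/3$ in the hidden word. These windows are separated from each other and from the known symbols by gaps of length about $l_k/3$ or more. By exponential mixing, $h(\xi|\G)\ge\delta_k(N_k\log2-O(1))$.

Consider next a passage of another level. Its controls are determined by $\G$ up to a negligible error. Suppose that its $v_1$ and its controls, in the coordinates of the discontinuous flow, are at distance at least $\eta$ from the walls. Each of $V'$, $V_0'$ is at least the distance from the value of the function to the walls. So both factors of $J$ are at least $\eta/2$ along the passage. Consequently $r$ varies by at most $O(\eta^{-4})$ times the largest change of the controls. The assumption fails with probability $O(\eta|\log\eta|)$, because $\sum\delta_jm_j<\infty$. Choosing a suitable negligible $\eta$, we see that $\G$ determines $r$ within $n_k^{-10}$, and the increment of $\sigma$ exactly, except for a negligible proportion of passages.

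We can now describe a long string of $\V_k$-data, given $\G$, by supplying the following.
\begin{itemize}
\item For each passage of level at least $k$, the carry into the first $\bar N_{k-1}$ digits.
\item For each passage of level $k$, the number of integer times in it.
\item For each exceptional passage, its position, this number, and the increment of $\sigma$.
\item The value of $\theta$ within $n_k^{-10}$ after each passage of the last two kinds, and also once in every $n_k^2$ passages.
\end{itemize}
This determines $\theta$ everywhere within $O(n_k^{-8})$. It therefore determines the marks and the cubes, except at a proportion $O(2^kn_k^{-8})$ of the passages, where we supply them too. As $r$ is integrable and $\sum\delta_jN_j^2<\infty$, the total cost is $O(\delta_k\log n_k)$ per passage. Given the increments of the deeper levels, $2^{\bar N_k}\sigma$ is a circle extension and adds no entropy. Thus $h(\V_k^+|\G)=O(\delta_k\log n_k)$, and \eqref{split} proves the lemma.
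\end{proof}

\section{The successive conjugating diffeomorphisms}

\subsection{Permutations of boxes}\label{boxes}
Write $u=(u^0,u^1,u^2)\in\TT^3$. Put $b_{k_0}=\lceil R_{k_0}^3\rceil$. For $k>k_0$ put $b_k=\lceil R_k^5\rceil$ if $k-1$ is special, and $b_k=\max(b_{k-1},\lceil R_k^3\rceil)$ otherwise. The special levels will be so sparse that $b_{k_j}=\lceil R_{k_j}^3\rceil$. For $k_j\le k<k_{j+1}$, a \emph{$k$-box} is a dyadic box with sides $2^{-b_k},2^{-j},2^{-j}$.

Choose a surjective function $\ell_k(u)\in\LL_k$ of the first $\lceil R_k\rceil$ digits of $u^0$, whose law is within $2^{-k}$ of the law of the label under $\mu$. The rest of the first $b_k$ digits form the \emph{key} $\kappa_k(u)$.

The \emph{full label} $\hat\ell_k(u)$ is $\ell_k(u)$ if $k$ is not special, and the $k$-box of $u$ if $k$ is special. To \emph{lift} a label is to choose uniformly one of the full labels which determine it. The special levels will ensure that the full labels eventually see the whole fiber.

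For $\ell\in\LL_k$ define a law $\Pi_\ell$ on vectors indexed by the \emph{offsets} $0\le t\le n_k-n_{k-1}$. Draw a word from $\mu_\ell$, take the label of its subword of length $n_{k-1}$ at each offset, and lift these labels independently.

There is a vector valued function $\mathbf l(\ell,\kappa)$ with the following property.
\begin{equation}\label{sampler}
\parbox{0.82\textwidth}{On any set of at most $2R_k$ offsets, the law of $\mathbf l(\ell,\kappa)$ for a uniform key $\kappa$ is within $2^{-k}$ of $\Pi_\ell$.}
\end{equation}
Indeed, draw its values independently from $\Pi_\ell$ and apply Hoeffding's inequality. There are $\exp O(R_k^2)$ sets of offsets and tuples of values, against at least $2^{R_k^3/2}$ keys. If $k-1$ is special, these numbers are $\exp O(R_k^4)$ and $2^{R_k^5/2}$.

Fix an offset $t$ and a string $\kappa$ of the same length as the key, and let $\oplus$ denote addition of digits modulo $2$. We define a map $\hat g_k^{\,t,\kappa}$, which permutes the $k$-boxes by translations, such that outside a set of measure $O(2^{-k})$
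\begin{equation}\label{decode}
\hat\ell_{k-1}\big(\hat g_k^{\,t,\kappa}u\big)=\mathbf l\big(\ell_k(u),\kappa_k(u)\oplus\kappa\big)_t .
\end{equation}
By stationarity of $\mu$, the right side has a law within $O(2^{-k})$ of that of $\hat\ell_{k-1}$. If $k-1$ is not special, a permutation of the $2^{b_k}$ dyadic arcs in $u^0$ therefore achieves \eqref{decode}.

If $k-1=k_j$, first use such a permutation to write the required box in the first $2j+b_{k-1}$ digits of $u^0$. The three shears
$$(a,a')\mapsto(a,a+a')\mapsto(-a',a+a')\mapsto(-a',a)$$
of $(\ZZ/2^j)^2$ move the first $j$ digits of $u^0$ to $u^1$. Shift the $b_k$ digits of $u^0$ cyclically by $j$ places, move the next $j$ digits to $u^2$ in the same way, and shift again.

Finally, select in the seed of level $k$ disjoint \emph{fields} of the length of the key, one for each index of a $k$-block. Suppose that for $\omega\in\Omega$ the time $0$ lies in a $(k-1)$-block which is contained in a $k$-block at offset $t$. Let $\kappa$ be the field for the index of that $k$-block, in the seed at the start of the current passage. We put $\hat g_k(\omega)=\hat g_k^{\,t,\kappa}$. This is defined outside a set of measure $O(2^{-k})$.

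\subsection{Properties of the diffeomorphisms $g_k$}

\begin{prop}\label{gates}
There are choices of $A_j,k_j,\beta_j$ as in Lemma \ref{clockB}, smooth families $g_k(\omega)$ of volume preserving diffeomorphisms of $\TT^3$, and functions $\vartheta_k:\Omega\to[0,1]$ with $\PP(\vartheta_k>0)=O(2^{-k})$, such that:
\begin{enumerate}
\item The maps $G_k(S\times\Id)G_k^{-1}$, $k=k_j+1$, converge in $C^\infty$ to a diffeomorphism $f$.
\item $g_k(\omega)u=\hat g_k(\omega)u$ outside a set of measure $O(2^{-k})$.
\item If $\vartheta_k(\omega)=0$ and the current passage has level less than $k$, then $g_k(\omega)$ depends only on $c$ and on $2^{\bar N_{k-1}}\sigma\bmod1$ at the start of the passage.
\item Outside a family of $k$-blocks of total density $O(2^{-k})$, each $g_m$ with $m>k$ takes the same value at all the times of a $k$-block at which $\vartheta_m=0$.
\end{enumerate}
\end{prop}

In the next two subsections we construct $g_k$ for $k_{j-1}<k-1\le k_j$. We work with the base map $S^{(j)}=S_j\times S_D$. The level $k_0+1$ is included in the stage $j=1$.

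\subsection{The functions $\vartheta_k$}
Let $\eta_k(w)$ be cutoff functions supported in $(\frac14,\frac34)$ and equal to $1$ on $[\frac13,\frac23]$. We require $\eta_k=1$ on the $2^{-k-10}$-neighborhood of $\operatorname{supp}\eta_{k+1}$, and derivatives $2^{O_r(k)}$. Put $\epsilon_k=4^{-k}/\log n_k$. Define three functions on $\Omega$, using standard rescaled cutoffs.
\begin{itemize}
\item $\vartheta^1$ is the function of $z_{k-1}$ equal to $\eta_k(w)$ times a cutoff which is $1$ for $|x|\le2|I_{i_{k-1}}|$ and $0$ for $|x|\ge4|I_{i_{k-1}}|$.
\item $\vartheta^2$ is the function on $D$ equal to $\eta_k(w)$ times a cutoff in $v_1$. This cutoff is $1$ within distance $\epsilon_k$ of $[0,2^{-k}]$ and of the zeros of $V'$, and $0$ beyond distance $2\epsilon_k$.
\item $\vartheta^3$ is supported in the steps of level less than $k$. There it is $\eta_k$, rescaled to the step, times a cutoff in the control. This cutoff is $1$ within distance $\epsilon_k$ of $\{0,\frac12\}$, and $0$ beyond distance $2\epsilon_k$.
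\end{itemize}
Put $\vartheta_k=1-\prod_i(1-\vartheta^i)$. This function is smooth, because $\vartheta^2=1$ near the discontinuities of $\vartheta^3$. Its support has measure $O(2^{-k})$. Using \eqref{flat} for $\vartheta^1$, we get $\|\vartheta_k\|_{C^r}\le n_k^{o(1)}$ for every $r$.

On the support of each $\vartheta^i$, the corresponding coordinate $w$ moves at speed at most $n_k^{-1+o(1)}$, and the other argument is constant along the flow. This bounds $\vartheta_k\circ S^{(j)}-\vartheta_k$ uniformly. By interpolation,
\begin{equation}\label{slow}
\|\vartheta_k\circ S^{(j)}-\vartheta_k\|_{C^r}\le n_k^{-1+o(1)}\quad\text{for every }r.
\end{equation}
The same bound on the speed, and the nesting of the cutoffs, give
\begin{equation}\label{nest}
\parbox{0.82\textwidth}{if $\vartheta_k>0$ at $\omega$ or at $S^{(j)}\omega$, then $\vartheta_m=1$ at both points for all $k_0<m<k$.}
\end{equation}
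When $z_{k-1}\ne z_{k-2}$, we use here that these points differ by a flow time $s_{j-1}$, which is $n_k^{o(1)}$ if $k_{j-1}$ is large.

\subsection{Construction of $g_k$}

\subsubsection{Conserved parameters}
When $z_{k-1}\in\T_{k-1}$ put $p=(x,\theta,e,\rho)$. Here $(x,t)$ are the coordinates of $z_{k-1}$ in the tower and $\theta=t\bmod1$. We take $e=e_j$ if $k-1=k_j$, and omit $e$ otherwise. In a passage of level less than $k$, we let $\rho$ be the value of $2^{\bar N_{k-1}}\sigma\bmod 1$ at its start. In the other passages we let $\rho$ be the current value, provided $w\notin[\frac13,\frac23]$.

A completed step of level less than $k$ changes $2^{\bar N_{k-1}}\sigma$ by an integer. Hence $\rho$ is smooth and invariant under the flow, outside the following two sets:
\begin{itemize}
\item the points with $w\in[\frac13,\frac23]$ and with $v_1$ in $[0,2^{-k}]$ or on a wall;
\item the points in the middle third of a step whose control is on a wall.
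\end{itemize}
An orbit segment of unit time which meets one of these sets, or an end of $\T_{k-1}$, stays in the interior of $\{\vartheta_k=1\}$. So if $\vartheta_k<1$ at $\omega$ or at $S^{(j)}\omega$, then either both points are outside the tower or $p$ has the same value at both.

The $(k-1)$-block containing the time $0$ began when $z_k=\Phi^{\theta-s}(\frac12,x)$, where $s=A_j\cos2\pi e$ or $s=0$. So the offset and the index in the definition of $\hat g_k$ are functions of $(x,\theta,e)$. The seed consists of the first $N_k$ digits of $\rho$.

Cut the range of $p$ into dyadic cubes of side $2^{-N_k}$. The tower charts have polynomially bounded derivatives. Hence, outside a set of measure $O(2^{-k})$, the offset, the index and the seed are defined and constant on the cube containing $p$. On each such cube we take the corresponding map $\hat g_k^{\,t,\kappa}$. On the other cubes, on those near the ends of $I'_{k-1}$, and outside the tower, we replace the permutations of arcs which enter this map by the identity.

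\subsubsection{Decomposition into shears}
Every permutation of $\{0,1\}^b$ is a product of $2b-1$ permutations, each of which changes only one coordinate, in a fixed order \cite{Be}. Such a factor exchanges the arcs $a$ and $a-\Delta$ for $a$ in a set $\mathcal S$. Here $\Delta$ is the value of the digit concerned, and this digit equals $1$ on $\mathcal S$.

We use the first digit $\iota$ of $u^1$ as a borrowed bit, as is done in reversible computation \cite{Ba}. Let $\Lambda_1$ perform successively
$$u^0\mapsto u^0+\Delta\iota,\qquad u^1\mapsto u^1+\tfrac12 1_{\mathcal S}(u^0),\qquad u^0\mapsto u^0-\Delta\iota .$$
On pairs $(\text{arc},\iota)$ it exchanges $(a,0)$ with $(a-\Delta,1)$ for $a\in\mathcal S$, and fixes the rest. Let $\Lambda_2$ add $\frac12$ to $u^1$ when $u^0\in\mathcal S\cup(\mathcal S-\Delta)$. Then $\Lambda_2\Lambda_1\Lambda_2\Lambda_1\Lambda_2$ is the required exchange of arcs, and it fixes $(u^1,u^2)$.

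The only complicated shears add $\frac12\mathsf t(p,u^0)$ to $u^1$, for some \emph{table} $\mathsf t$ with values $0$ and $1$. We conjugate them to very small shears, as in the constructions of distorted elements in \cite{CF}. Write $(\frac12,0)=a^++a^-$, with $a^+$ unstable and $a^-$ stable for $\Gamma$, and let $d=\lceil R_k^9\rceil$. The translation of $(u^1,u^2)$ by $\mathsf t a^\pm$ is the conjugate by $\Gamma^{\pm d}$ of the translation by $\mathsf t\,\Gamma^{\mp d}a^\pm$. We write $\Gamma$ as the product of the shears by $\{u^2\}$ and by $\{u^1\}$.

Thus our map is a product of $L=R_k^{O(1)}$ shears. Those of the \emph{first kind} do not depend on $p$, and are given by piecewise affine functions with bounded values and slopes and at most $2^k$ jumps. Those of the \emph{second kind} are given by a table multiplied by a vector of length at most $2^{-d}$.

\subsubsection{Smoothing}
Smooth each of these functions by changing it near its jumps, on a set of relative measure $2^{-k}/L$. For the tables, use the same margins of the parameter cubes throughout. The rest of a cube is its \emph{core}. The shears preserve volume, so for $p$ in a core their product changes on a set of measure $O(2^{-k})$.

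The shears of the first kind now have $C^r$ norms $n_k^{o(1)}$. A smoothed table, as a function of $(\omega,u)$, has $C^r$ norm at most $2^{rR_k^8}$ for large $k$. This is absorbed by the factor $2^{-d}$.

Run the shears one after another, each in unit time with a fixed bump function as its rate. We get a divergence free field $\Xi(\omega,s,u)$, $0\le s\le L$, with $C^r$ norms $n_k^{o(1)}$ in all variables. Let $g_k(\omega)$ be its flow from time $0$ to time $L(1-\vartheta_k(\omega))$. This family is smooth on all of $\Omega$, since it is the identity near the discontinuities of $p$.

The tables agree at $\omega$ and $S^{(j)}\omega$ unless $\vartheta_k=1$ at both points. Therefore
$$c_k(\omega)=g_k(S^{(j)}\omega)\,g_k(\omega)^{-1}$$
is the flow of $\Xi(\omega,\cdot,\cdot)$ between the times $L(1-\vartheta_k(\omega))$ and $L(1-\vartheta_k(S^{(j)}\omega))$. By \eqref{slow}, $\|c_k-\Id\|_{C^r}\le n_k^{-1+o(1)}$. Where $c_k\ne\Id$, the map $G_{k-1}$ is the identity at both points by \eqref{nest}. Consequently
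\begin{equation}\label{step}
\big\|G_k(S^{(j)}\times\Id)G_k^{-1}-G_{k-1}(S^{(j)}\times\Id)G_{k-1}^{-1}\big\|_{C^r}\le n_k^{-1+o(1)} .
\end{equation}

\subsection{Choice of $k_j$ and $\beta_{j+1}$, and convergence}\label{choice}
Take $k_0$ large and $\beta_1$ rational. Once $\beta_j$ is known, choose $A_j$ as in Lemma \ref{clockB}.

The estimates above depend on the finitely many functions $s_i$ involved. Those at the levels which involve only $s_1,\dots,s_j$ are uniform for $\beta_{j+1}$ near $\beta_j$. Choose $k_j$ so large that, at such levels $k>k_j$, the estimates of measure hold with constants independent of $j$, and \eqref{step} is at most $n_k^{-1/2}$ for $r\le j$. We also require $b_{k_j}=\lceil R_{k_j}^3\rceil$. Now construct $g_k$ for all $k\le k_j+1$.

Next choose $\beta_{j+1}$, and restrict all later choices, so that the requirements of \S\ref{C} hold together with the following two.
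\begin{itemize}
\item Replacing $S^{(j)}$ by $S^{(j+1)}$ or by $S$ changes $G_{k_j+1}(S^{(j)}\times\Id)G_{k_j+1}^{-1}$ by less than $2^{-j}$ in $C^j$.
\item Outside a set of measure $2^{-k_j}$, and for $|t|\le n_{k_j+2}$, the points $S^t\omega$ and $(S^{(j)})^t\omega$ lie in the same unit floors of the towers, index arcs, cubes and cores, at all levels up to $k_j+1$.
\end{itemize}
The second is possible because these finitely many sets have null boundaries.

The first requirement and \eqref{step} give convergence in $C^\infty$. The limit preserves volume, so it is a diffeomorphism. This is (1) of Proposition \ref{gates}. Properties (2) and (3) follow from the construction and the second requirement.

For (4), the map $g_m$ is constant as long as $\vartheta_m=0$ and its parameter stays in one core. At a given time the parameter lies in a core with probability $1-O(2^{-m})$. Up to a further probability $O(2^{-m})$, it can leave the core during a $k$-block only in two ways. Either a passage of level greater than $k$ meets the block, which has probability $O(2^{-k})$ by Lemma \ref{freq}. Or $z_{m-1}$ crosses an end of its tower, which is impossible for $m=k+1$ and has probability $O(n_k/n_{m-1})$ otherwise. Summation over $m>k$ completes the proof of Proposition \ref{gates}. \qed

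\section{Checking the conditions of Proposition \ref{criterion}}

\subsection{The two systems}
In $X\times C$, attach to each $k$-block, $k\ge k_0$, the label of the $P$-name on it, and lift all these labels independently. Call the resulting system $\hat X$. Let $Z_k$ be the full label of the $k$-block containing the time $0$, or a blank symbol if there is no such block.

The lifts have finite total entropy. By (T1), applied to each special level, $\hat X\cong X\times C\times B_1$ for a Bernoulli shift $B_1$. By Lemma \ref{clockB}, $B=C\times B_1$ is Bernoulli. So $\hat X\cong X\times B$ is ergodic.

Let $Y$ be the system $(\Omega\times\TT^3,f)$ with its volume, and $u_k=G_k(\omega)^{-1}u$. Given $\omega$, the point $u_k$ is uniform. By Proposition \ref{gates}(1), along an orbit
\begin{equation}\label{evolution}
u_{k'}(t')=\lim_{j\to\infty}\,(g_{k'+1}\cdots g_{k_j+1})(S^{t'}\omega)\ \big[(g_{k+1}\cdots g_{k_j+1})(S^t\omega)\big]^{-1}u_k(t).
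\end{equation}

Call a time \emph{$k$-clean} if $\vartheta_m=0$ for all $m>k$ and the current passage has level at most $k$. This fails with probability $O(2^{-k})$. By averaging, we can fix a \emph{reference} position in the $k$-blocks which is $k$-clean with probability $1-O(2^{-k})$. Let $Z_k'$ be $\hat\ell_k(u_k)$ at the reference time of the $k$-block containing $0$. Let it be blank if there is no such block or if that time is not $k$-clean. By \eqref{evolution} and Proposition \ref{gates}(4),
\begin{equation}\label{constant}
\parbox{0.82\textwidth}{with probability $1-O(2^{-k})$, the point $u_k$ is the same at time $0$ and at the reference time.}
\end{equation}

Conditions (1) and (2) of Proposition \ref{criterion} are now clear. The full labels are constant on blocks and have entropy $n_k^{o(1)}$ per block, and their laws were matched in \S\ref{boxes}.

Define $\varphi_{k-1}(\hat\ell,c,U)$ as follows. Let $\ell$ be the label determined by $\hat\ell$. Use the noise at the first time of the current $k$-block to draw a vector from $\Pi_\ell$, and take its coordinate at the offset of the current $(k-1)$-block. If this is undefined, take the blank symbol.

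\subsection{Conditions (3) and (4) for $\hat X$}
Let $\X_k^\circ$ be generated by $C$ and the labels of levels at least $k$ before lifting. Given $\X_k^\circ$, their lifts are independent of $X$. Let $\zeta$ be the name on a $k$-block, $\ell$ its label, and $\nu$ its law given $\X_k$ and the names on the earlier $k$-blocks. Let $\varkappa\ge1/(2n_k)$ be the frequency of the $k$-blocks. We have
$$h(\zeta|C)\ge\varkappa n_kh,\qquad h(\X_k^\circ|C)\le\varkappa H(\ell)+\sum_{m>k}R_m^{0.7}/n_m,$$
and $h(\zeta|\X_k)\ge h(\zeta|C)-h(\X_k^\circ|C)$. So the mean of $\KL(\nu|\mu_\ell)$ is
$$H(P^{n_k})-H(\ell)-\varkappa^{-1}h(\zeta|\X_k)\le E(n_k)+2n_k\sum_{m>k}R_m^{0.7}/n_m\le R_k^{1/100}+1 .$$

By Lemmas \ref{labels} and \ref{coupling}, there is a noise over $\X_k$ which draws words from the laws $\mu_\ell$ agreeing with the true names in all but a proportion $O(2^{-k})$ of the letters. The $(k-1)$-blocks not contained in a single letter have total density $O(2^{-k})$. Where a simulated label of level $k-1$ agrees with the true one, use the true lift. This proves (3).

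Every finite partition of $\hat X$ is approximated by a function of $c$, of finitely many symbols of the $P$-name, and of the independent choices made for the lifts at finitely many levels. For large $k$ we may replace the symbols by the simulated ones and count those choices as noise. This proves (4).

\subsection{Condition (3) for $Y$}\label{three}
Let $\F$ be the factor generated by $C$, by $\V_k^+$, and by the following data for all $m$-blocks with $m\ge k$: whether the reference time is $m$-clean and, if so, the $m$-box of $u_m$ at that time. It contains $\Y_k\vee\V_k$. We estimate how far the entropy of the seeds of level $k$, given $\F$, falls below its maximum per unit time.

Given $\V_k^+$, the loss is $O(\delta_k\log n_k)$ by Lemma \ref{seeds}. The factor $C$ is independent of $D$ and costs nothing. The indicators of cleanness have entropy $O(k2^{-k}/n_k)$ over $C$. By \eqref{evolution} and Proposition \ref{gates}(3), the joint law of the boxes given $\omega$ depends only on the data already listed. So the boxes cost nothing either. The total loss is $O(k2^{-k}/n_k)$.

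Call a $k$-block \emph{fresh} if its reference time is $k$-clean, and the last passage of level at least $k$ marked before its end has the following properties. It has level exactly $k$, it ends before the block begins, and it starts less than $q_{i_{k+1}}/3$ steps before the block. Freshness is $\F$-measurable. By Lemma \ref{freq} it fails with probability $O(k^{-10})$.

Fresh blocks which follow the same passage have different indices. So the fields $\kappa$ used by the fresh blocks are disjoint groups of digits of the successive seeds, in $\F$-measurable positions. The other digits have entropy at most $\log2$ each. Hence these fields lose at most $O(k2^{-k})$ of their maximal entropy per block. By Pinsker's inequality and Lemma \ref{coupling}, they agree outside probability $O(k^{-10})$ with strings which are independent and uniform given $\F$. The same holds for $\kappa_k(u_k)\oplus\kappa$ at the reference times, since the key is $\F$-measurable there.

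By \eqref{constant}, Proposition \ref{gates}(2) and \eqref{decode}, outside probability $O(k^{-10})$ we have
$$Z_{k-1}'=\mathbf l\big(\ell_k(u_k),\kappa_k(u_k)\oplus\kappa\big)_t,$$
with $u_k$ taken at the reference time and $t$ the current offset. A $k$-block contains at most $2R_k$ blocks of level $k-1$. So \eqref{sampler} and Lemma \ref{coupling} give a noise $U'$ over $\F$ with
\begin{equation}\label{strong}
\PP\big(Z_{k-1}'\ne\varphi_{k-1}(Z_k',c,U')\big)=O(k^{-10}).
\end{equation}
This is (3), with a noise over the larger factor $\Y_k\vee\V_k$.

\subsection{Condition (4) for $Y$}
Let $Q$ be a finite partition and $\varepsilon>0$. Choose $i$ such that, with probability at least $1-\varepsilon$, we have $u_{m-1}=\hat g_m(\omega)u_m$ for all $m>i$. On this event, for $k=k_j$, the $k$-box of $u_i$ is determined by the $k$-box of $u_k$, by $c$, and by the seeds of levels at most $k$. The partition $Q$ is a fixed function of $(\omega,u_i)$, the boxes shrink to points, and the $\V_k$ generate $D$. By \eqref{constant}, for a large special $k$ there are a finite $\V_{k+1}$-measurable partition $Q_0$ and a map $\varphi$ with
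$$\PP\big(Q\ne\varphi(Z_k',c,Q_0)\big)<3\varepsilon .$$
Since $h(Z_k'|C)\to0$, this shows in particular that $h(Y)=h(S)=h$.

Now let $K$ be much larger than $k$. Apply \eqref{strong} at the levels $m=k+1,\dots,K$, attaching the $m$-th noise along $\Y_{m-1}\vee\V_{k+1}$. These noises combine into one noise $U$ over $\Y_K\vee\V_{k+1}$. If $k$ was taken large, $Q$ is $4\varepsilon$-close to a function of $(Z_K',c,Q_0,U)$.

It remains to turn $Q_0$ into noise. By Lemma \ref{sourceB}, $D$ has an independent generator, and
$$h(D|\Y_K)\ge h(D)-h(\Y_K|C)\to h(D).$$
By Pinsker's inequality and Lemma \ref{coupling}, this generator agrees, with probability tending to $1$, with a copy independent of $\Y_K$. The same is then true for the fixed partition $Q_0$. Attach the copy along $\Y_K\vee\V_{k+1}$. Together with $U$ it forms a noise over $\Y_K$, and (4) follows.

\subsection{Proof of Theorem \ref{main}}
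All four conditions persist when $Y$ is multiplied by $B$, because the coordinates of $B$ count as noise. The systems $\hat X\cong X\times B$ and $Y\times B$ have the same entropy, which is larger than $h(C)$. By Proposition \ref{criterion} they are isomorphic. In particular $Y$ is ergodic, and (T2) gives $X\cong Y$. The manifold $C\times D\times\TT^3$ has dimension $6+8+3=17$. Neither it nor its volume depends on $T$. \qed

\section{Other directions and open problems}

\subsection{Faster growth of information}
Theorem \ref{main} gives a sufficient condition only. We used the hypothesis to keep the number of steps in a passage, and the number of shears in $g_k$, below every power of $n_k$. The standard generator of the $[T_0,T_0^{-1}]$ transformation with $T_0$ Bernoulli has $I(n)\asymp\sqrt n$, and is not covered.

\begin{prob}
Does Theorem \ref{main} hold when $I(n)=O(n^\gamma)$ for some $\gamma<1$?
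\end{prob}

\subsection{Low dimension and analyticity}
We made no attempt to reduce the dimension. It cannot be lowered to two, since weakly mixing area preserving surface diffeomorphisms of positive entropy are Bernoulli \cite{P}. Flat functions are essential in both factors of our base.

\begin{prob}
Does Ornstein's $K$-automorphism have a smooth model in dimension three? Does it have a real analytic model in some dimension?
\end{prob}

\end{document}
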